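\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\Ch}{\mathcal C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}

\title[On the absence of localization for the Pauli operator]{On the absence of localization\\ for the two-dimensional Pauli operator\\ with a random magnetic field}
\author{Claude}
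\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Pauli and Dirac operators in the plane with an ergodic random magnetic field $B$ having the same law as $-B$. We prove that no energy is dynamically localized, whatever the strength of the disorder. In every energy window, transport is at least diffusive, up to a logarithm and along a sequence of times. This establishes the delocalization part of the prediction of spectrum-wide criticality for Dirac fermions in a random vector potential.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the Pauli operator in $L^2(\R^2)$, with components
\[
P_\pm=(-i\partial_{x_1}-A_1)^2+(-i\partial_{x_2}-A_2)^2\pm B(x)\,,
\]
and with the massless Dirac operator $D$, for which $D^2=P_-\oplus P_+$. The magnetic field $B=\partial_{x_1}A_2-\partial_{x_2}A_1$ is a real random field with smooth realizations. We always assume that
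\begin{equation}\label{A1}
B \text{ is stationary and ergodic on $\R^2$, and }\ \E\sup_{|x|\le 1}|B(x)|<\infty\,,
\end{equation}
and, for the main results, that
\begin{equation}\label{A2}
B\text{ and }-B\text{ have the same law.}
\end{equation}
Both conditions hold for smooth centered stationary Gaussian fields whose correlations tend to zero, with no restriction on the variance.

The question is whether such a field can localize a particle. Let $Q=(-\frac12,\frac12)^2$ and $\Pi_\pm(E)=\one_{[0,E]}(P_\pm)$. Following~\cite{BES}, the localization length $\ell_\pm(E)$ is defined by
\[
\ell_\pm(E)^2=\E\int_Q\int_{\R^2}|x-y|^2\,|\Pi_\pm(E;x,y)|^2\,dx\,dy\,.
\]
For $H\in\{P_+,P_-,D\}$ and a real $g\in C_0^\infty(\R)$, the mean square displacement is
\[
M_{H,g}(t)=\E\,\bigl\|\,|x|\,e^{-itH}g(H)\one_Q\bigr\|_{\HS}^2\,.
\]
An interval $I$ is said to be dynamically localized if $M_{H,g}$ is bounded for every $g\in C_0^\infty(I)$.

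The scaling theory~\cite{AALR} predicts that in two dimensions all energies are localized, and the usual exceptions for a spinless particle are the isolated critical energies of the quantum Hall effect. The Dirac operator with a random vector potential was analyzed by Ludwig, Fisher, Shankar and Grinstein~\cite{LFSG}, who found that it is critical at zero energy (see also~\cite{HL}). Field theoretic arguments~\cite{OGM} and numerical work~\cite{NRKMF,SKF} later led to the conjecture that \emph{all} its energies are critical, and in particular that none is localized. Sbierski, Karcher and Foster~\cite{SKF} call this spectrum-wide quantum criticality. The phenomenon is delicate, since it can disappear in lattice models with the same symmetries~\cite{Alt}.

The rigorous results that we know for random magnetic fields go in the opposite direction: for the operator without the term $\pm B$, localization near spectral edges is proved in~\cite{EH,U1,U2}. The closest result on delocalization is due to F.~Germinet, A.~Klein and J.~Schenker.

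\begin{theorem}[{\cite{GKS}}]\label{thm:GKS}
Consider the Landau Hamiltonian perturbed by a bounded Anderson potential with a bounded single-site density, and suppose that the Landau bands are disjoint. Then each band contains an energy near which the time-averaged moment of order $n$ of the position is at least $c_nT^{n/4-6}$ for large $T$.
\end{theorem}

This gives one energy per band and the transport exponent $1/4$. Its proof starts from spectral gaps, in which the Hall conductance is known. In our setting no gap is available, and the conclusion holds at every energy.

\begin{theorem}\label{thm:length}
Assume~\eqref{A1} and~\eqref{A2}. Then $\ell_+(E)=\ell_-(E)=\infty$ for every $E>0$.
\end{theorem}

Because no energy is exceptional, we reach the diffusive exponent $1/2$, and already for the second moment.

\begin{theorem}\label{thm:transport}
Assume~\eqref{A1} and~\eqref{A2}. Let $H\in\{P_+,P_-,D\}$, and let $g\in C_0^\infty(0,\infty)$ be real and not identically zero. Then
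\begin{equation}\label{eq:main}
\int_1^\infty\frac{M_{H,g}(t)}{t^2}\,dt=\infty\,.
\end{equation}
In particular, for every $\epsilon>0$,
\begin{equation}\label{eq:limsup}
\limsup_{t\to\infty}\frac{(\log t)^{1+\epsilon}}{t}\,M_{H,g}(t)=\infty\,.
\end{equation}
The spectrum is almost surely $[0,\infty)$ for $P_\pm$ and $\R$ for $D$, and it contains no dynamically localized open interval.
\end{theorem}

Our tool comes from the work of B.~Helffer and M.~Persson Sundqvist~\cite{HPS} on the Dirichlet Pauli operator, which builds on~\cite{AC,EV,EKP}. On a bounded domain they solve $\Delta\psi=B$ with $\psi=0$ on the boundary, and the substitution $u=e^{-\psi}v$ turns the Pauli form into a weighted norm of $\bar\partial v$. The size of $\psi$ then governs the ground state energy. We use this substitution twice. On small discs, where $\psi$ is small, it gives bounds that are valid for unbounded fields. More importantly, it shows that the inverse of the Dirac operator is locally a weighted Cauchy kernel, whose residue does not depend on $B$. This residue turns out to be the difference of the Hall conductances $\Ch$ of the two spin components, defined in~\eqref{eq:C}.

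\begin{theorem}\label{thm:sum}
Assume~\eqref{A1}. If $E>0$ and both $\ell_+(E)$ and $\ell_-(E)$ are finite, then
\[
\Ch(\Pi_-(E))-\Ch(\Pi_+(E))=1\,.
\]
\end{theorem}

Under~\eqref{A2} the two conductances are opposite, so they equal $\pm\frac12$. But a finite localization length forces them to be integers.

Section~\ref{sec:prel} fixes the notation, and the bounds on small discs are in Section~\ref{sec:local}. Integrality is proved in Section~\ref{sec:int} and Theorem~\ref{thm:sum} in Section~\ref{sec:sum}. The two main theorems follow in Section~\ref{sec:proofs}, and Section~\ref{sec:ex} contains examples.

Two remarks on the origin and the scope of the results are in order.

\begin{remark}
The half-integer Hall conductance of a single Dirac cone is the parity anomaly of~\cite{NS,Red}. For continuum Dirac operators with a mass gap it is studied in~\cite{Bal}. That it should prevent localization when time reversal holds on average is an idea from the physics literature~\cite{OGM,NRKMF,FK}. Our contribution is a proof which assumes neither a gap nor weak disorder, and the resulting lower bound on transport.
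\end{remark}

\begin{remark}
We do not determine the spectral type, nor do we address the finer predictions of~\cite{SKF} on conductance and multifractality. The bound~\eqref{eq:limsup} concerns a sequence of times, and we prove no diffusive upper bound. Electric potentials are not covered, because they destroy the factorization~\eqref{eq:fact}.
\end{remark}

\section{Preliminaries}\label{sec:prel}

\subsection{The scalar potential}
We identify $x=(x_1,x_2)$ with $x_1+ix_2$, write $z$ for multiplication by this number, and put $\bar\partial=\frac12(\partial_{x_1}+i\partial_{x_2})$. We fix the gauge $A(x)=(-x_2,x_1)\int_0^1B(tx)\,t\,dt$ and let
\[
d=2\bar\partial-i(A_1+iA_2)\,.
\]
By cutting off and mollifying, $C_0^\infty(\R^2)$ is a core for the maximal realizations of $d$ and of its formal adjoint. These realizations are therefore adjoint to each other, and our self-adjoint operators are
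\begin{equation}\label{eq:fact}
P_-=d^*d\,,\qquad P_+=dd^*\,,\qquad D=\begin{pmatrix}0&d^*\\ d&0\end{pmatrix}.
\end{equation}
They depend continuously on $B\in C^\infty(\R^2)$ in the strong resolvent sense, so their Borel functions are measurable. The polar decomposition of $d$ gives $f(P_+)d\subset d\,f(P_-)$ and $f(P_-)d^*\subset d^*f(P_+)$ for bounded Borel $f$. Under complex conjugation,
\begin{equation}\label{eq:conj}
\overline{P_-[B]}=P_+[-B]\,.
\end{equation}

Let $\Omega$ be a disc of radius $r$. As in~\cite{HPS}, let $\psi$ solve
\begin{equation}\label{eq:psi}
\begin{cases}
\Delta\psi=B&\text{in }\Omega\,,\\
\psi=0&\text{on }\partial\Omega\,.
\end{cases}
\end{equation}
Comparison with the torsion function of the disc gives
\begin{equation}\label{eq:torsion}
|\psi|\le \tfrac14r^2\sup\nolimits_\Omega|B|\,.
\end{equation}
In $\Omega$ we have $A=(-\partial_{x_2}\psi,\partial_{x_1}\psi)+\nabla\phi$ for a smooth real $\phi$. With $\Psi=\psi-i\phi$,
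\begin{equation}\label{eq:conjugation}
d=2e^{-\Psi}\,\bar\partial\,e^{\Psi}\,,\qquad d^*=-2e^{\overline\Psi}\,\partial\,e^{-\overline\Psi}\qquad\text{in }\Omega\,.
\end{equation}

\subsection{Covariant kernels}
The following framework is standard, see~\cite{BES,BGKS}. For $a\in\R^2$ there is a real function $\phi_a$, depending on $B$, such that $U_au=e^{i\phi_a}u(\cdot+a)$ satisfies $d[B(\cdot+a)]=U_a\,d[B]\,U_a^*$. A measurable random operator or integral kernel is \emph{covariant} if it transforms in the same way. We call it \emph{bounded} if its operator norm is bounded independently of $B$. Matrix-valued kernels, needed for $D$, are treated entry by entry.

Let $\K$ be the Hilbert space of covariant kernels with the scalar product
\[
\langle X,Y\rangle=\E\int_Q\int_{\R^2}\overline{X(x,y)}\,Y(x,y)\,dx\,dy
\]
and the norm $\|X\|_2$. The expectation of the integrand depends only on $x-y$. Hence $\langle X^*,Y^*\rangle=\langle Y,X\rangle$. For a bounded set $\Lambda$, the operators $X\one_\Lambda$ and $\one_\Lambda X$ are almost surely Hilbert--Schmidt, and
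\begin{equation}\label{eq:trace}
\E\tr\bigl((\one_QX)(Y\one_Q)\bigr)=\langle X^*,Y\rangle\,.
\end{equation}
Bounded elements are dense in $\K$: restrict $X$ to the set where $|X(x,y)|\le n$ and $|x-y|\le n$.

A bounded covariant operator $S$ acts on $\K$ from the left, in the variable $x$, and from the right by $XS=(S^*X^*)^*$. On bounded elements both actions are compositions, so by density they commute. Moreover,
\begin{equation}\label{eq:module}
\|SXT\|_2\le\|S\|\,\|X\|_2\,\|T\|\,,\qquad \langle X,SYT\rangle=\langle S^*XT^*,Y\rangle\,.
\end{equation}

For $k\in\R^2$ put $\alpha_kX=e^{ik\cdot x}Xe^{-ik\cdot x}$. This preserves covariance and is a strongly continuous unitary group on $\K$. If $S$ is bounded, then $\alpha_kS\to S$ and $\alpha_kS^*\to S^*$ strongly as $k\to0$. By dominated convergence, $(\alpha_kS)X\to SX$ and $X\alpha_kS\to XS$ in $\K$. We also have
\begin{equation}\label{eq:alphad}
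\alpha_kd=d-i\kappa\,,\qquad \alpha_kd^*=d^*+i\bar\kappa\,,\qquad\text{where }\kappa=k_1+ik_2\,.
\end{equation}

Let $\W$ be the set of $X\in\K$ such that $|x-y|\,X(x,y)$ belongs to $\K$. By Fatou's lemma, $X\in\K$ belongs to $\W$ if and only if $\|\alpha_kX-X\|_2=\mathcal O(|k|)$. In that case
\[
\delta_kX:=\lim_{s\to0}\frac{\alpha_{sk}X-X}{is}
\]
exists in $\K$ and has the kernel $k\cdot(x-y)X(x,y)$. The identity
\begin{equation}\label{eq:leibniz}
\alpha_k(XY)-XY=(\alpha_kX-X)\,\alpha_kY+X(\alpha_kY-Y)
\end{equation}
shows that the bounded elements of $\W$ form an algebra on which $\delta_k$ obeys the Leibniz rule. We write $\delta_1,\delta_2$ for the two coordinate directions, and set $\delta=\delta_1+i\delta_2$ and $\bar\delta=\delta_1-i\delta_2$. Thus $\delta X=[z,X]$ and $(\delta X)^*=-\bar\delta(X^*)$.

Let $p\in\W$ be an orthogonal projection and $p^\perp=1-p$. The Leibniz rule gives
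\begin{equation}\label{eq:offdiag}
p^\perp\delta_kp=(\delta_kp)\,p\,.
\end{equation}
The Hall conductance of $p$ is defined by the Kubo formula, which we write as
\begin{equation}\label{eq:C}
\Ch(p)=\pi\bigl(\|p^\perp\bar\delta p\|_2^2-\|p^\perp\delta p\|_2^2\bigr)\,.
\end{equation}

\section{Local bounds from the scalar potential}\label{sec:local}

\begin{lemma}\label{lem:local}
Let $\beta(y)=\sup_{|x-y|\le1}|B(x)|$. Every $u\in\Dom P_\pm$ is continuous and satisfies, with an absolute constant $C$,
\[
|u(y)|^2\le C\,(1+\beta(y))\,\|(P_\pm+1)u\|^2\,.
\]
Consequently $f(H)\in\K$ for $H\in\{P_+,P_-,D\}$ and every bounded Borel function $f$ with compact support.
\end{lemma}

\begin{proof}
By~\eqref{eq:conj} it is enough to treat $P_-$. Continuity follows from elliptic regularity. Let $\Omega$ and $\Omega'$ be the discs centered at $y$ with radii $r=(1+\beta(y))^{-1/2}$ and $r/2$. By~\eqref{eq:torsion}, $|\psi|\le\frac14$ in $\Omega$. Put $v=e^{\Psi}u$ and $w=e^{-\overline\Psi}du$. Then~\eqref{eq:conjugation} gives
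\[
2\bar\partial v=e^{2\psi}w\,,\qquad 2\partial w=-e^{-\overline\Psi}P_-u\,.
\]
Apply the Cauchy--Pompeiu formula with a cut-off function, and use that $1/|x|$ is locally in $L^{4/3}$. After scaling, Young's inequality yields
\begin{align*}
|v(y)|&\le C\bigl(r^{-1}\|v\|_{L^2(\Omega')}+r^{1/2}\|\bar\partial v\|_{L^4(\Omega')}\bigr)\,,\\
r^{1/2}\|w\|_{L^4(\Omega')}&\le C\bigl(\|w\|_{L^2(\Omega)}+r\|\partial w\|_{L^2(\Omega)}\bigr)\,.
\end{align*}
Hence $|u(y)|\le C(r^{-1}\|u\|+\|du\|+r\|P_-u\|)\le Cr^{-1}\|(P_-+1)u\|$.

It follows that $(P_\pm+1)^{-1}$ has a kernel whose row at $y$ has squared $L^2$ norm at most $C(1+\beta(y))$. By~\eqref{A1}, this operator belongs to $\K$. The last claim follows from~\eqref{eq:module}.
\end{proof}

In particular, $\ell_\pm(E)<\infty$ means exactly that $\Pi_\pm(E)\in\W$.

\begin{lemma}\label{lem:smooth}
If $f\in C_0^\infty(\R)$ and $H\in\{P_+,P_-,D\}$, then $f(H)\in\W$. The norm of $|x-y|f(H)(x,y)$ in $\K$ stays bounded when $f$ ranges over a bounded subset of $C_0^\infty(\R)$.
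\end{lemma}

\begin{proof}
Since $f(D^2)=f(P_-)\oplus f(P_+)$, we may take $H=D$. By~\eqref{eq:alphad}, $\|\alpha_kD-D\|=|k|$. Duhamel's formula gives $\|\alpha_ke^{itD}-e^{itD}\|\le|t||k|$, and Fourier inversion gives $\|\alpha_kf(D)-f(D)\|\le C_f|k|$ with $C_f=\frac1{2\pi}\int|t\hat f(t)|\,dt$. Choose $h\in C_0^\infty(\R)$ with $f=fh$. By~\eqref{eq:leibniz} and Lemma~\ref{lem:local},
\[
\|\alpha_kf(D)-f(D)\|_2\le|k|\,\bigl(C_f\|h(D)\|_2+C_h\|f(D)\|_2\bigr)\,.\qedhere
\]
\end{proof}

\section{The quantization theorem of Bellissard--van Elst--Schulz-Baldes revisited}\label{sec:int}

The next statement is essentially due to~\cite{BES}. Since we work in the continuum with a random gauge and need the exact hypothesis $p\in\W$, we include a proof. It is modeled on the Bott index of~\cite{HaL}. We use one known fact: if the difference of two orthogonal projections is of trace class, its trace is an integer~\cite{ASS}.

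\begin{proposition}\label{prop:int}
Assume~\eqref{A1}. If $p\in\W$ is an orthogonal projection, then $\Ch(p)\in\mathbb Z$.
\end{proposition}

\begin{proof}
Fix a smooth map $n\colon\R^2\to S^2$ of degree one which is constant outside the unit disc. Let $\gamma=n\cdot\sigma$, where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices, and let $\gamma_\infty$ be its value at infinity. Then $\gamma^2=1$, $\tr\gamma=0$ and $\tr(\gamma\,\partial_i\gamma\,\partial_j\gamma)=2i\,n\cdot(\partial_in\times\partial_jn)$. Thus
\begin{equation}\label{eq:degree}
\int_{\R^2}\tr(\gamma\,\partial_i\gamma\,\partial_j\gamma)\,dx=8\pi i\,\varepsilon_{ij}\,,
\end{equation}
with $\varepsilon$ antisymmetric and $\varepsilon_{12}=1$. On $L^2(\R^2;\mathbb C^2)$ put $\gamma_R=\gamma(\cdot/R)$ and
\[
Y=p^\perp\gamma_Rp=p^\perp[\gamma_R,p]\,.
\]

\subsubsection*{Approximation of $Y$}
Let $m(h)=\E|p(y+h,y)|^2$, so that $\int|h|^2m(h)\,dh<\infty$. The difference between $[\gamma_R,p]$ and the kernel $R^{-1}\sum_j(\delta_jp)(x,y)\,(\partial_j\gamma)(y/R)$ has mean square Hilbert--Schmidt norm
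\[
\int m(h)\,\bigl\|R\bigl(\gamma(\cdot+h/R)-\gamma\bigr)-h\cdot\nabla\gamma\bigr\|_{L^2}^2\,dh\,.
\]
The squared norm in the integrand is at most $C|h|^2$ and tends to zero as $R\to\infty$. Therefore $\E\|Y-Y_0\|_{\HS}^2\to0$, where
\[
Y_0(x,y)=R^{-1}\sum_jZ_j(x,y)\,(\partial_j\gamma)(y/R)\,,\qquad Z_j=p^\perp\delta_jp\,.
\]
Moreover $\E\|Y_0\|_{\HS}^2\le C\sum_j\|Z_j\|_2^2$. Let $Y_0'$ be defined like $Y_0$, with $Z_j$ replaced by bounded elements $Z_j'\in\K$. Then $\|Y_0'\|=\mathcal O(1/R)$ and $\E\|Y_0-Y_0'\|_{\HS}^2\le C\sum_j\|Z_j-Z_j'\|_2^2$, which we can make arbitrarily small. We conclude that
\begin{equation}\label{eq:small}
\|Y\|^2\,\|Y\|_{\HS}^2\to0\quad\text{in probability as }R\to\infty\,.
\end{equation}

\subsubsection*{An almost integer trace}
On $\Ran p\otimes\mathbb C^2$ consider the self-adjoint contraction $S=p\gamma_Rp$ and the involution $S_\infty=p\gamma_\infty p$. The difference $S-S_\infty$ is of trace class, since $\one_\Lambda p$ is Hilbert--Schmidt for bounded $\Lambda$. Its trace is zero, since $\gamma_R-\gamma_\infty$ is a traceless matrix at each point. Also $1-S^2=Y^*Y$ is of trace class. With $\sgn0=1$, we have for $|s|\le1$
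\[
\bigl|\sgn s-s-\tfrac12s(1-s^2)\bigr|=\tfrac12(1-|s|)^2(2+|s|)\le(1-s^2)^2\,.
\]
So $\sgn S-S$ is of trace class, and $\tr(\sgn S-S)=\tr(\sgn S-S_\infty)\in2\mathbb Z$. Since $\tr(SY^*Y)=\tr(\gamma_RY^*Y)$, we obtain
\begin{equation}\label{eq:almost}
\operatorname{dist}\bigl(\tfrac14\tr(\gamma_RY^*Y),\,\mathbb Z\bigr)\le\tfrac12\|Y\|^2\,\|Y\|_{\HS}^2\,.
\end{equation}

\subsubsection*{The limit}
The functions $\zeta_{ij}(y)=\int\overline{Z_i(x,y)}Z_j(x,y)\,dx$ are gauge invariant and stationary, with mean $\langle Z_i,Z_j\rangle$. We have
\[
\tr(\gamma_RY_0^*Y_0)=R^{-2}\sum_{i,j}\int\tr(\gamma\,\partial_i\gamma\,\partial_j\gamma)(y/R)\,\zeta_{ij}(y)\,dy\,.
\]
Approximate the weights uniformly by step functions and apply the mean ergodic theorem. By~\eqref{eq:degree}, the right-hand side converges in $L^1(\mathbb P)$ to
\[
8\pi i\bigl(\langle Z_1,Z_2\rangle-\langle Z_2,Z_1\rangle\bigr)=4\pi\bigl(\|Z_1+iZ_2\|_2^2-\|Z_1-iZ_2\|_2^2\bigr)=-4\,\Ch(p)\,.
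\]
The same limit holds with $Y$ in place of $Y_0$. Now~\eqref{eq:small} and~\eqref{eq:almost} give the result.
\end{proof}

\section{The residue of the Cauchy kernel and the sum rule}\label{sec:sum}

Fix $E>0$ and write $p=\Pi_-(E)$ and $q=\Pi_+(E)$. We split $d$ into its low energy part and the inverse of its high energy part,
\[
J=d\,p\,,\qquad K=d^*P_+^{-1}q^\perp\,.
\]
These are bounded covariant operators, with $J^*=d^*q$ and $K^*=d\,P_-^{-1}p^\perp$. They satisfy
\begin{equation}\label{eq:JK}
J=qJp\,,\quad K=p^\perp Kq^\perp\,,\quad dK=q^\perp\,,\quad Kd\subset p^\perp\,,\quad K^*d^*\subset q^\perp\,.
\end{equation}

The first lemma holds for each realization of the field.

\begin{lemma}\label{lem:residue}
The operator $\one_Q[z,K]\one_Q$ has a kernel which is continuous on $\overline Q\times\overline Q$ and equals $1/2\pi$ on the diagonal.
\end{lemma}

\begin{proof}
Use~\eqref{eq:psi} and~\eqref{eq:conjugation} in the disc $\Omega=\{|x|<3\}$. Take $\chi\in C_0^\infty(\Omega)$ with $\chi=1$ for $|x|\le2$. Let $G$ and $N$ be the operators from $L^2(Q)$ to $L^2(\R^2)$ with kernels
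\[
G(x,y)=\chi(x)\,\frac{e^{\Psi(y)-\Psi(x)}}{2\pi(x-y)}\,,\qquad
N(x,y)=2\bar\partial\chi(x)\,\frac{e^{\Psi(y)-\Psi(x)}}{2\pi(x-y)}\,.
\]
Since $1/(2\pi x)$ is a fundamental solution of $2\bar\partial$, we have $Gf\in\Dom d$ and $dGf=f+Nf$ for $f\in L^2(Q)$. Applying $K$ and using~\eqref{eq:JK}, we get
\[
K\one_Q=G-pG-KN\,.
\]
By elliptic regularity the spectral projection $p$ has a smooth kernel. As $G$ is weakly singular and compactly supported, $pG$ has a continuous kernel. Next, $y\mapsto N(\cdot,y)$ is continuous from $\overline Q$ to $C_0^\infty(\Omega)$, and
\[
KN(\cdot,y)=(P_-+1)^{-1}K\,(P_++1)N(\cdot,y)\,.
\]
By Lemma~\ref{lem:local}, $KN$ also has a continuous kernel. So on $\overline Q\times\overline Q$ the kernel of $[z,K]$ is $e^{\Psi(y)-\Psi(x)}/2\pi$ plus $(x-y)$ times a continuous function.
\end{proof}

From now on we suppose that $p,q\in\W$, and we put
\[
a_-=p^\perp\delta p\,,\quad b_-=p^\perp\bar\delta p\,,\quad a_+=q^\perp\delta q\,,\quad b_+=q^\perp\bar\delta q\,.
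\]
The second lemma expresses that $d$ commutes with $z$, while $[d,\bar z]=2$.

\begin{lemma}\label{lem:algebra}
The following identities hold in $\K$:
\begin{align}
a_-&=Ka_+J\,, & b_-&=Kb_+J+2Kp\,,\label{eq:I}\\
b_+&=K^*b_-J^*\,, & a_+&=K^*a_-J^*-2K^*q\,.\label{eq:II}
\end{align}
Moreover, almost surely,
\begin{equation}\label{eq:III}
\one_Q[z,K]\one_Q=\one_Q\bigl(b_-^*K-Ka_+\bigr)\one_Q\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_k$, and note that $e^{ik\cdot x}$ preserves the domains of $d$ and $d^*$.

\subsubsection*{Proof of~\eqref{eq:I} and~\eqref{eq:II}}
By~\eqref{eq:JK} and~\eqref{eq:alphad},
\[
p^\perp(\alpha p-p)=Kd\,\alpha p=K\,\alpha J+i\kappa K\alpha p=K(\alpha q-q)\,\alpha J+i\kappa K\alpha p\,.
\]
In the last step we used $\alpha J=\alpha q\,\alpha J$ and $Kq=0$. Replace $k$ by $sk$, divide by $is$ and let $s\to0$. Every term converges in $\K$, and
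\[
p^\perp\delta_kp=K(\delta_kq)J+\kappa Kp\,.
\]
The same computation with $d^*$ in place of $d$ gives
\[
q^\perp\delta_kq=K^*(\delta_kp)J^*-\bar\kappa K^*q\,.
\]
For the two coordinate directions $\kappa=1$ and $\kappa=i$. Forming the combinations $\delta_1\pm i\delta_2$, and using $K=Kq^\perp$ and $K^*=K^*p^\perp$, we obtain the four identities.

\subsubsection*{Proof of~\eqref{eq:III}}
We have $\alpha K=(\alpha K)dK+(\alpha K)q$, and $(\alpha K)d=1-\alpha p+i\kappa\,\alpha K$ on $\Dom d$. Since $pK=0$ and $\alpha K\,\alpha q=0$, this gives
\[
\alpha K-K=i\kappa\,(\alpha K)K-(\alpha p-p)K-(\alpha K)(\alpha q-q)\,.
\]
Multiply by $\one_Q$ on both sides and form difference quotients as before. The left-hand side converges in norm, and the first term on the right converges strongly. The other two converge in $\K$, hence almost surely in Hilbert--Schmidt norm along a subsequence. Thus
\[
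\one_Q[k\cdot x,K]\one_Q=\one_Q\bigl(\kappa K^2-(\delta_kp)K-K\delta_kq\bigr)\one_Q\,.
\]
In the combination $\delta_1+i\delta_2$ the term $K^2$ cancels. Finally $K\delta q=Ka_+$, and $(\delta p)K=(\delta p)p^\perp K=-b_-^*K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
By~\eqref{eq:I}, \eqref{eq:II} and~\eqref{eq:module},
\begin{align*}
\|b_-\|_2^2&=\langle K^*b_-J^*,b_+\rangle+2\langle b_-,Kp\rangle=\|b_+\|_2^2+2\langle b_-,Kp\rangle\,,\\
\|a_+\|_2^2&=\langle a_-,Ka_+J\rangle-2\langle K^*q,a_+\rangle=\|a_-\|_2^2-2\langle K^*q,a_+\rangle\,.
\end{align*}
Hence
\begin{equation}\label{eq:diff}
\Ch(p)-\Ch(q)=2\pi\bigl(\langle b_-,Kp\rangle-\langle K^*q,a_+\rangle\bigr)\,.
\end{equation}
By~\eqref{eq:offdiag}, $b_-^*=p\,b_-^*$ and $a_+=a_+q$. So~\eqref{eq:III} can be written as
\[
\one_Q[z,K]\one_Q=(\one_Qp)(b_-^*K\one_Q)-(\one_QKa_+)(q\one_Q)\,.
\]
All four factors on the right are Hilbert--Schmidt, so this operator is of trace class. By~\eqref{eq:trace}, the expectation of its trace is
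\[
\langle p,b_-^*K\rangle-\langle q,Ka_+\rangle=\langle b_-,Kp\rangle-\langle K^*q,a_+\rangle\,.
\]
On the other hand, the trace of a trace class operator with a continuous kernel on $\overline Q\times\overline Q$ is the integral of the kernel along the diagonal. (Compress it to the step functions of finer and finer dyadic partitions.) By Lemma~\ref{lem:residue} the trace is $1/2\pi$, and~\eqref{eq:diff} gives the theorem.
\end{proof}

\section{Absence of localization and lower bounds on transport}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
By~\eqref{eq:conj} and~\eqref{A2}, the kernel of $\Pi_+(E)$ has the same law as the complex conjugate of the kernel of $\Pi_-(E)$. So $\ell_+(E)=\ell_-(E)$. Suppose that they are finite. Complex conjugation exchanges $\delta$ and $\bar\delta$, so~\eqref{eq:C} gives $\Ch(\Pi_+(E))=-\Ch(\Pi_-(E))$. Theorem~\ref{thm:sum} then yields $\Ch(\Pi_-(E))=\frac12$, which contradicts Proposition~\ref{prop:int}.
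\end{proof}

We pass from energy to time by Plancherel's theorem. The identity~\eqref{eq:planch} below is a version of the relation between the localization length and the conductivity found in~\cite{BES,SWM}.

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Put
\[
m(t)=\bigl\|\,|x-y|\,\bigl(e^{-itH}g(H)\bigr)(x,y)\bigr\|_2^2\,.
\]
Taking adjoints shows that $m$ is even, and it is locally bounded by Lemma~\ref{lem:smooth}. Since $|y|^2\le\frac12$ on $Q$, each of $m(t)$ and $M_{H,g}(t)$ is at most twice the other plus $\|g(H)\|_2^2$. Suppose that~\eqref{eq:main} fails. Then $m(t)/(1+t^2)$ is integrable on $\R$.

For $s\in\R$ let $h_s(\lambda)=e^{\lambda-s}\one_{(-\infty,s]}(\lambda)$ and $X_s=(gh_s)(H)$. The map $s\mapsto X_s$ belongs to $L^1\cap L^2(\R;\K)$, and
\[
\int_\R e^{-its}X_s\,ds=\frac{e^{-itH}g(H)}{1+it}\,.
\]
Multiply the kernels by $\min(|x-y|,n)$, apply Plancherel's theorem in $L^2(\R;\K)$ and let $n\to\infty$. By monotone convergence,
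\begin{equation}\label{eq:planch}
\int_\R\bigl\|\,|x-y|\,X_s(x,y)\bigr\|_2^2\,ds=\frac1{2\pi}\int_\R\frac{m(t)}{1+t^2}\,dt<\infty\,.
\end{equation}
So there is an $s>0$ with $g(s)\ne0$ and $X_s\in\W$. Choose $\theta\in C_0^\infty(\{g\ne0\})$ with $\theta=1$ near $s$, and put
\[
f(\lambda)=\theta(\lambda)e^{s-\lambda}/g(\lambda)\,,\qquad f_1=\theta\,\one_{(-\infty,s]}\,.
\]
By Lemma~\ref{lem:smooth}, $f_1(H)=f(H)X_s$ is a product of two bounded elements of $\W$, so it belongs to $\W$.

Let $H=P_\pm$. On $[0,\infty)$ the function $\one_{[0,s]}-f_1$ agrees with an element of $C_0^\infty(\R)$. Hence $\Pi_\pm(s)\in\W$, contrary to Theorem~\ref{thm:length}.

Let $H=D$. Since $\sigma_3D\sigma_3=-D$, we also have $f_1(-D)\in\W$. The function $\one_{[-s,s]}(\lambda)-f_1(\lambda)-f_1(-\lambda)$ belongs to $C_0^\infty(\R)$. Hence
\[
\Pi_-(s^2)\oplus\Pi_+(s^2)=\one_{[-s,s]}(D)\in\W\,,
\]
which is again impossible.

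This proves~\eqref{eq:main}. Since $M_{H,g}$ is locally bounded and $1/(t(\log t)^{1+\epsilon})$ is integrable at infinity, \eqref{eq:limsup} follows. In particular $M_{H,g}$ is unbounded, and $g(H)$ does not vanish almost surely. By ergodicity the spectrum is non-random, so it contains $[0,\infty)$. The negative energies of $D$ are covered by the symmetry $\sigma_3D\sigma_3=-D$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Gaussian disorder}
Let $\rho\in C_0^\infty(\R^2)$ be real, let $W_1,W_2$ be independent white noises, and take for $B$ the curl of $(\rho*W_1,\rho*W_2)$. This is the model of~\cite{LFSG,SKF} with an ultraviolet cut-off. Conditions~\eqref{A1} and~\eqref{A2} hold for every $\rho$, so the theorems apply both below and above the freezing transition predicted in~\cite{HL}. They also apply to $B=\rho*W_1$, for which the flux itself has short range correlations.

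\subsection{Alloy type fields}
Let $B(x)=\sum_{n\in\mathbb Z^2}\omega_n\,\rho(x-n-\xi)$, where the $\omega_n$ are independent, identically distributed, symmetric and integrable, and $\xi$ is independent of them and uniform in $Q$. The random shift $\xi$ only serves to make $B$ stationary under $\R^2$. No density is required of $\omega_n$, so Bernoulli variables are allowed.

\subsection{Periodic fields}
Let $B_0$ be smooth and doubly periodic, with $B_0(\cdot+a)=-B_0$ for some $a\in\R^2$. A uniformly distributed translate of $B_0$ satisfies~\eqref{A1} and~\eqref{A2}. Thus the Pauli and Dirac operators with field $B_0$ have no spectral gaps.

\subsection{Constant fields}
If $B=1$ and $0<E<2$, then $\Pi_+(E)=0$ and $\Pi_-(E)$ is the projection on the lowest Landau level, which has density $1/2\pi$. Here $a_-=0$ and $b_-=2Kp$ with $\|Kp\|_2^2=1/4\pi$. So $\Ch(\Pi_-(E))=1$, in agreement with Theorem~\ref{thm:sum}. This example shows that~\eqref{A2} cannot be omitted from Theorem~\ref{thm:length}. If $B$ equals $1$ or $-1$ with probability $\frac12$ each, then~\eqref{A2} holds and $\Ch(\Pi_-(E))=\frac12$, although $E$ lies in a gap. So ergodicity cannot be omitted either.

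\end{document}
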